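\documentclass{amsart}
\usepackage{amssymb,amsmath}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\ch}{\mathcal H}
\newcommand{\cF}{\mathcal F}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cL}{\mathcal L}
\newcommand{\bC}{\mathbf C}
\newcommand{\bd}{\mathbf d}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Tangent flows with regular phases]{Uniqueness of tangent flows with
regular phases in Lagrangian Mean Curvature Flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

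\begin{abstract}
We prove that a tangent flow of a zero-Maslov Lagrangian mean curvature flow,
in $\C^n$ or in a compact Calabi--Yau manifold of any dimension, is unique
whenever each of its phases is a multiplicity-one cone with smooth link. Cones
of different phases may intersect or coincide, so the tangent flow may have
non-isolated singularities and higher multiplicity. We assume neither
integrability of the cones, nor exactness of the Lagrangians, nor any curvature
bound. The same holds for blow-downs of ancient solutions in $\C^n$. The proof
rests on a {\L}ojasiewicz inequality with a logarithmic gain for Huisken's
Gaussian area, which we derive from a bound for the flux of the Lagrangian angle
through its level sets.
\end{abstract}

\maketitle

\section{Introduction}

We study whether a singularity of Lagrangian Mean Curvature Flow has a single
tangent flow. Let $X$ be either $\C^n$ or a compact Calabi--Yau manifold of
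complex dimension $n\geq 2$, with complex structure $J$ and parallel holomorphic
volume form $\Omega$. An immersed oriented Lagrangian $L\subset X$ is
\emph{graded}, or zero-Maslov, if $\Omega|_L=e^{i\theta}\vol_L$ for a smooth
real function $\theta$, the Lagrangian angle. Its mean curvature vector in $X$
is then $J\nabla\theta$. A \emph{graded flow} is a smooth family of graded
Lagrangian immersions $F:L\times[t_1,0)\to X$, without boundary and proper on
compact time intervals, such that
\begin{equation}\label{eq:flow}
 \partial_tF=J\nabla\theta,\qquad \partial_t\theta=\Delta\theta .
\end{equation}
We embed $X$ isometrically in some $\R^m$, so that the point under consideration
is the origin and $T_0X=\C^n$. Balls are Euclidean, and area is counted with
multiplicity. We always assume that for some $\Lambda\geq1$ the area measure
$\mu$ of each $L_t=F(L,t)$ satisfies
\begin{equation}\label{eq:bounds}
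 |\theta|\leq\Lambda,\qquad \mu(B_r(x))\leq\Lambda r^n
 \quad\text{for all } x\in\R^m,\ r>0 .
\end{equation}
For closed $L$ this follows from the maximum principle and the monotonicity
formula.

Put $\tilde L_\tau=(-t)^{-1/2}L_t$, where $\tau=-\log(-t)$. With
$\rho(x)=(4\pi)^{-n/2}e^{-|x|^2/4}$, the Gaussian area and the Gaussian density
at $(0,0)$ are
\[
 \cF(L)=\int_L\rho\,d\mu,\qquad \Theta_{(0,0)}=\lim_{\tau\to\infty}\cF(\tilde L_\tau).
\]
To keep track of the angle we use the measure $\hat\mu_L=(x,\theta)_\#\mu$ on
$\R^m\times\R$, and we write $\hat\mu_\tau$ for that of $\tilde L_\tau$. Under
\eqref{eq:bounds}, weak convergence of these measures is metrized by
\[
 \bd(\hat\mu,\hat\nu)=\sup\Big\{\Big|\int\varphi\rho\,d\hat\mu-\int\varphi\rho\,d\hat\nu\Big|
 \ :\ \|\varphi\|_{C^2(\R^m\times\R)}\leq1\Big\}.
\]

A \emph{graded cone} $\cC$ consists of distinct real numbers
$\theta_1,\dots,\theta_N$ and integral special Lagrangian cones
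$\bC_1,\dots,\bC_N\subset\C^n$, where $\bC_j$ is calibrated by
$\mathrm{Re}(e^{-i\theta_j}\Omega)$. We call the $\bC_j$ the \emph{phases} of
$\cC$ and put
\[
 \hat\mu_\cC=\sum_j\mu_{\bC_j}\otimes\delta_{\theta_j},\qquad
 \cF(\cC)=\sum_j\cF(\bC_j).
\]
Neves \cite[Theorem A]{Neves07} showed that every subsequential limit of
$\hat\mu_\tau$ as $\tau\to\infty$ has this form. The tangent flows at $(0,0)$
are, for negative times, these static cones. We say that $\cC$ has
\emph{regular phases} if each $\bC_j$ has multiplicity one and a smooth
embedded link, which may be disconnected. There is no condition on the relative
position of different phases.

\begin{theorem}\label{thm:main}
Let $\cC$ be a graded cone with regular phases, and let $\Lambda\geq1$ and
$\gamma>0$. There are $\delta>0$ and $C<\infty$ with the following property.
Suppose that a graded flow in $X$ satisfies \eqref{eq:bounds} and
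\begin{itemize}
\item[i)] $\bd(\hat\mu_{\tau_0},\hat\mu_\cC)<\delta$ for some $\tau_0>1/\delta$,
\item[ii)] $\Theta_{(0,0)}\geq\cF(\cC)$.
\end{itemize}
Then $\bd(\hat\mu_\tau,\hat\mu_\cC)<\gamma$ for all $\tau\geq\tau_0$, and
$\hat\mu_\tau$ converges to a measure $\hat\mu'$ with
\[
 \bd(\hat\mu_\tau,\hat\mu')\leq\frac{C}{\log(2+\tau-\tau_0)} .
\]
\end{theorem}

Uniqueness follows. A \emph{blow-down} of a flow defined for all $t<0$ is a
subsequential limit of $\hat\mu_\tau$ as $\tau\to-\infty$.

\begin{corollary}\label{cor:unique}
Consider a graded flow in $X$ which satisfies \eqref{eq:bounds}.
\begin{itemize}
\item[a)] If one tangent flow at $(0,0)$ is a graded cone $\cC$ with regular
phases, then it is the only one, and
$\bd(\hat\mu_\tau,\hat\mu_\cC)\leq C/\log\tau$ for large $\tau$.
\item[b)] If $X=\C^n$, the flow is ancient, and one blow-down is a graded cone
with regular phases, then it is the only blow-down.
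\end{itemize}
\end{corollary}

In a Calabi--Yau threefold the hypothesis can be checked from densities alone.

\begin{corollary}\label{cor:three}
Let $n=3$ in Corollary \ref{cor:unique}. If one tangent flow is a graded cone
all of whose phases have density less than two, then the tangent flow is unique.
\end{corollary}

These results cover, in every dimension, the tangent flows attached to the
basic singularity models in Joyce's programme \cite{Joyce15}:
\begin{itemize}
\item two transverse planes, as at a Lawlor neck pinch;
\item two planes of different phases meeting along a line, the blow-down of the
translators of Joyce, Lee and Tsui \cite{JLT10};
\item a double plane whose sheets have phases differing by $\pi$, as at a cusp;
\item any multiplicity-one special Lagrangian cone with smooth link, such as the
Harvey--Lawson cone \cite{HL82}.
\end{itemize}
They also cover arbitrary sums of such cones with different phases.

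Schulze \cite{Schulze14} proved uniqueness of closed, smooth, multiplicity-one
tangent flows by applying the {\L}ojasiewicz inequality of Simon \cite{Simon83}
to the monotone quantity of Huisken \cite{Huisken90}. Theorem \ref{thm:main} and
Corollary \ref{cor:unique} are modelled on his two statements. Round cylinders
were treated by Colding and Minicozzi \cite{CM15}, and asymptotically conical
shrinkers by Chodosh and Schulze \cite{CS21}. The preprint \cite{OpenAI26}
treats all first singularities of closed embedded surfaces in $\R^3$. In all
these cases the tangent flow is smooth and has multiplicity one. At a
singularity of a graded flow this never happens.

Much less is known about singular tangent flows. Stolarski \cite{Stolarski}
proved uniqueness of minimal cones with smooth link when the mean curvature is
bounded. Fang and Han \cite{FangHan} proved it for hypercones with smooth link
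under stability, non-resonance and rigidity hypotheses. The works closest to
ours concern Lagrangian flows. Lotay, Schulze and Sz\'ekelyhidi \cite{LSS}
proved uniqueness of a pair of transverse planes for rational flows of surfaces.
Li and Sz\'ekelyhidi \cite{LiSz} proved it for exact flows in $\C^n$ when the
cone has multiplicity one, is integrable, and has a smooth connected link. They
also treated special Lagrangian unions of transverse planes in $\C^2$. See
\cite{Lawlor26,CQZ} for recent work on Lawlor neck pinches in $\C^n$ and on
tangent flows consisting of two planes.

We remove exactness, rationality, integrability and connectedness, and we allow
non-isolated singularities and higher multiplicity. We do not settle uniqueness
for all graded flows. The case in which a single phase has multiplicity or a
singular link is not covered, and it includes the uniqueness problem for tangent
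cones of special Lagrangian currents.

The main step is the inequality
\begin{equation}\label{eq:introloj}
 |\cF(L)-\cF(\cC)|\leq C\frac{\eps}{|\log\eps|^2}
\end{equation}
for graded Lagrangians $L$ near $\cC$ whose shrinker defect is at most $\eps$,
see Lemma \ref{lem:loj}. It is weaker than a {\L}ojasiewicz inequality with a
power, but as in Kurdyka's work \cite{Kurdyka98} it still gives finite length.
It requires no control of the necks and folds that may join the sheets of $L$.

In section \ref{sec:angle} we show that the flux of $\theta$ through its level
sets is $O(\eps)$. This is a quantitative form of the familiar fact that graded
shrinkers are minimal cones, compare \cite{Wang01,Neves07}. We combine it with
De Giorgi's iteration \cite{DeGiorgi57} and with the idea, used by Menne
\cite{Menne16}, of comparing a function on a varifold with several medians. The
outcome is that, up to the error in \eqref{eq:introloj}, $\cF(L)$ is determined
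by the area of $L$ in a fixed annulus. This part holds for all graded
Lagrangians. In section \ref{sec:cone} we estimate the area in the annulus, one
phase at a time, using Simon's finite-dimensional reduction and Stokes' theorem
in place of a graphical representation. Section \ref{sec:convergence} contains
the proofs of \eqref{eq:introloj} and of the results stated above.

\section{The Lagrangian angle and Gaussian area}\label{sec:angle}

A \emph{slice} is a properly immersed graded Lagrangian $L\subset\lambda X$,
$\lambda\geq1$, without boundary, which satisfies \eqref{eq:bounds}. We put
$\varrho=0$ if $X=\C^n$ and $\varrho=1/\lambda$ otherwise. Constants in this
section depend only on $X$ and $\Lambda$, and integrals are over $L$ with
respect to $\mu$.

Extend $J$ by zero on the normal spaces of $\lambda X$. The mean curvature
vector of $L$ in $\R^m$ is
\[
 \vec H=J\nabla\theta+\vec P,\qquad \vec P\perp T(\lambda X),\qquad
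 |\vec P|+|DJ|\leq C\varrho .
\]
We define
\[
 \Phi=\vec H+\frac{x^\perp}{2},\qquad \|\Phi\|^2=\int|\Phi|^2\rho ,
\]
where ${}^\perp$ is the projection to the normal space of $L$ in $\R^m$.
Throughout, $\eps$ is a positive number with
\begin{equation}\label{eq:eps}
 \|\Phi\|+\varrho\leq\eps .
\end{equation}
We will use the pointwise bounds
\begin{equation}\label{eq:pointwise}
 |\nabla\theta|\leq|\vec H|\leq|\Phi|+\tfrac12|x|,\qquad
 |\vec H|+|x^\perp|\leq C\big(|\nabla\theta|+|\Phi|+\varrho\big).
\end{equation}

\begin{lemma}\label{lem:flux}
If $u$ is bounded and locally Lipschitz on $L$, with $\int|\nabla u|^2\rho<\infty$,
then
\begin{equation}\label{eq:weak}
 \Big|\int\langle\nabla u,\nabla\theta+J\Phi\rangle\rho\Big|\leq C\eps\sup|u| .
\end{equation}
If $I\subset\R$ is a finite union of intervals of total length $|I|$, then
\begin{equation}\label{eq:flux}
 \int_{\{\theta\in I\}}|\nabla\theta|^2\rho\leq\eps^2+C\eps|I| .
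\end{equation}
\end{lemma}

\begin{proof}
Let $Y$ be the tangential part of $Jx$. Since $L$ is Lagrangian,
\[
 Y=Jx^\perp=2(\nabla\theta+J\Phi).
\]
As $J$ is skew-symmetric, $|\dv_L(Jx)|\leq C\varrho|x|$ and
$\langle x^T,Jx\rangle=-\langle x^\perp,Jx\rangle$. Therefore
\[
 \dv_L(\rho Y)=\Big(\dv_L(Jx)+\langle\vec H,Jx\rangle-\tfrac12\langle x^T,Jx\rangle\Big)\rho
 =\big(\dv_L(Jx)+\langle\Phi,Jx\rangle\big)\rho .
\]
By \eqref{eq:bounds} and \eqref{eq:eps} the $L^1$-norm of this function is at
most $C\eps$. The field $u\rho Y$ and its divergence are integrable, so we may
integrate by parts and obtain \eqref{eq:weak}.

For \eqref{eq:flux} take $u=g(\theta)$ with $g(s)=|I\cap(-\infty,s)|$, and use
$2\langle\nabla\theta,\nabla\theta+J\Phi\rangle\geq|\nabla\theta|^2-|\Phi|^2$.
\end{proof}

From now on $q=n/(n-1)$. The Michael--Simon inequality \cite{MS73} states that
\begin{equation}\label{eq:MS}
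 \Big(\int_N f^q\Big)^{1/q}\leq C(n)\Big(\int_N|\nabla f|+|\vec H|f+\int_{\partial N}f\Big)
\end{equation}
for every immersed $n$-manifold $N\subset\R^m$ and every compactly supported
Lipschitz function $f\geq0$ on $N$. It implies that sets of small area are in
fact very small.

\begin{lemma}\label{lem:small}
For every $\Gamma\geq1$ there are $c_0>0$ and $C<\infty$, depending only on $n$
and $\Gamma$, with the following property. Let $R\geq1$ and $M>0$, let $w$ be
locally Lipschitz on $L$, and put $S=\{w>0\}\cap B_{R+1}$. Suppose that
\[
 |\nabla w|+|\vec H|\leq\Gamma+G\ \text{ a.e.\ on }S,\qquad
 \int_SG^2\leq M,\qquad \mu(S)\leq c_0 .
\]
Then $\mu(\{w\geq1\}\cap B_R)\leq CM^q$.
\end{lemma}

\begin{proof}
Put $a(s)=\mu(\{w>s\}\cap B_{R+1-s})$. For $0\leq s<s'\leq1$ apply
\eqref{eq:MS} to
\[
 f=\min\Big\{1,\frac{(w-s)_+}{s'-s}\Big\}\cdot
   \min\Big\{1,\frac{(R+1-s-|x|)_+}{s'-s}\Big\}.
\]
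This gives
\begin{equation}\label{eq:iter}
 a(s')^{1/q}\leq\frac{C}{s'-s}\big(a(s)+a(s)^{1/2}M^{1/2}\big)
 \leq\frac{C}{s'-s}\max\{a(s),M\}.
\end{equation}
Let $s_i=\frac12-2^{-i-1}$. If $a(\frac12)>M$, then $a(s_i)>M$ for all $i$, and
hence $a(s_{i+1})\leq(C2^i)^qa(s_i)^q$. For small $c_0$ this forces
$a(s_i)\to0$, a contradiction. Thus $a(\frac12)\leq M$, and \eqref{eq:iter} with
$s=\frac12$, $s'=\frac34$ proves the lemma.
\end{proof}

For $\eps\leq1$, \eqref{eq:flux} bounds the total energy of $\theta$ by $C\eps$.
On bounded sets one can do better.

\begin{proposition}\label{prop:inner}
Let $\kappa=1/(2n-1)$. For $\eps\leq1$ and $R\geq1$,
\[
 \int_{B_R}\big(|\vec H|+|x^\perp|\big)\leq Ce^{CR^2}\eps,\qquad
 \int_{B_R}\big(|\vec H|^2+|x^\perp|^2\big)\leq Ce^{CR^2}\eps^{1+\kappa}.
\]
\end{proposition}

\begin{proof}
Write $A\lesssim B$ for $A\leq Ce^{CR^2}B$. Since
$\int_{B_R}|\Phi|^2\lesssim\eps^2$, by \eqref{eq:pointwise} it suffices to prove
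both bounds for $|\nabla\theta|$.

Fix $\Gamma\geq1$ with $|\vec P|\leq\Gamma$, and let $c_0$ be given by Lemma
\ref{lem:small}. Taking quantiles of $\theta$ on $B_{R+1}$, we find a set
$Z\subset[-\Lambda,\Lambda]$ of at most $CR^n$ points, containing
$\pm\Lambda$, such that
\[
 \mu(\{\theta\in U\}\cap B_{R+1})\leq c_0
\]
for each component $U$ of $[-\Lambda,\Lambda]\setminus Z$. Let
$u=\dist(\theta,Z)\leq\Lambda$. For $\eps\leq s\leq\Lambda$, \eqref{eq:flux}
gives
\begin{equation}\label{eq:near}
 \int_{\{u\leq4s\}\cap B_{R+1}}|\nabla\theta|^2\lesssim\eps s .
\end{equation}
Let $\psi\geq0$ be a Lipschitz function which equals $1$ on $[1,2]$ and vanishes
outside $(\frac12,4)$. For a component $U$, let $w=\psi(u/s)$ on
$\{\theta\in U\}$ and $w=0$ elsewhere. Then
$|\nabla w|+|\vec H|\leq\Gamma+C|\nabla\theta|/s$. By \eqref{eq:near}, Lemma
\ref{lem:small} applies with $M\lesssim\eps/s$. Summing over $U$ we obtain
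\begin{equation}\label{eq:shell}
 \mu(\{s\leq u\leq2s\}\cap B_R)\lesssim(\eps/s)^q .
\end{equation}

By \eqref{eq:near}, \eqref{eq:shell} and the Cauchy--Schwarz inequality,
\[
 \int_{\{u\leq\eps\}\cap B_R}|\nabla\theta|\lesssim\eps,\qquad
 \int_{\{s\leq u\leq2s\}\cap B_R}|\nabla\theta|\lesssim\eps\,(\eps/s)^{(q-1)/2}.
\]
Summing over $s=2^k\eps$, $k\geq0$, proves the first bound.

For the second, take $s=\eps^\kappa$. The set $\{u\leq s\}$ contributes
$\lesssim\eps^{1+\kappa}$ by \eqref{eq:near}. By \eqref{eq:shell}, summed
dyadically, the rest of $L\cap B_R$ has area
$\lesssim\eps^{(1-\kappa)q}=\eps^{1+\kappa}$. There we use
$|\nabla\theta|^2\leq2|\Phi|^2+R^2$.
\end{proof}

Fix a smooth radial function $\chi\geq0$ on $\R^m$, with compact support in
$\{1<|x|<2\}$, whose integral over an $n$-plane through the origin is $1$. Then
$\cF(\bC)=\int_\bC\chi$ for every $n$-dimensional cone $\bC$. For slices this
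remains true up to a small error.

\begin{proposition}\label{prop:local}
If $\eps\leq\frac12$, then
\[
 \Big|\cF(L)-\int\chi\Big|\leq C\frac{\eps}{|\log\eps|^2}.
\]
\end{proposition}

\begin{proof}
Regard $\rho$ and $\chi$ as functions of $r=|x|$ and put
\[
 h(r)=r^{-n}\int_0^r(\rho-\chi)(s)\,s^{n-1}\,ds .
\]
Then $h(|x|)$ is smooth and $nh+rh'=\rho-\chi$. Hence
\[
 \dv_L(hx)=\rho-\chi-\frac{h'}{r}|x^\perp|^2 .
\]
The first variation formula and $\vec H=\Phi-x^\perp/2$ give
\begin{equation}\label{eq:radial}
 \cF(L)-\int\chi=\int\Big(\frac{h'}{r}+\frac h2\Big)|x^\perp|^2-\int h\langle\Phi,x^\perp\rangle .
\end{equation}
For $r\geq2$, the normalization of $\chi$ and an integration by parts show that
\[
 h=-r^{-n}\int_r^\infty\rho\,s^{n-1}\,ds=-\frac{2\rho}{r^2}+O\Big(\frac{\rho}{r^4}\Big),
 \qquad \frac{h'}{r}=\frac{\rho-nh}{r^2}=\frac{\rho}{r^2}+O\Big(\frac{\rho}{r^4}\Big).
\]
So the leading terms in $h'/r+h/2$ cancel, and \eqref{eq:radial} yields
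\[
 \Big|\cF(L)-\int\chi\Big|\leq C\eps^2+C\int\frac{|x^\perp|^2}{1+|x|^4}\,\rho .
\]
By \eqref{eq:pointwise} and \eqref{eq:flux} with $I=[-\Lambda,\Lambda]$, we have
$\int|x^\perp|^2\rho\leq C\eps$. Using this outside $B_R$ and Proposition
\ref{prop:inner} inside, we bound the last integral by
\[
 Ce^{CR^2}\eps^{1+\kappa}+C\eps R^{-4}.
\]
Choose $R^2=c|\log\eps|$, with $c$ so small that $e^{CR^2}\leq\eps^{-\kappa/2}$.
This proves the claim if $R\geq1$. Otherwise $\eps$ is bounded below, and the
claim follows from \eqref{eq:bounds}.
\end{proof}

\section{Area near a regular cone}\label{sec:cone}

Write $A_s=\{x\in\R^m:1/s<|x|<s\}$. Let $\bC\subset\R^m$ be the cone over a
smooth, closed, connected, embedded submanifold $\Sigma^{n-1}$ of the unit
sphere, and suppose that $\bC$ is calibrated by a constant $n$-form $\omega$.
Constants may now also depend on $\bC$.

We consider oriented $n$-manifolds $N$ with boundary, properly immersed in
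$A_8$, of area at most $8^n\Lambda$. We put $\beta=\ch^{n-1}(\partial N)$ and
\[
 e_1=\beta+\int_N\big(|\vec H|+|x^\perp|\big),\qquad
 e_2=\beta+\int_N\big(|\vec H|^2+|x^\perp|^2\big).
\]

\begin{proposition}\label{prop:cone}
There are $\sigma_0>0$, $\alpha\in(0,1]$ and $C<\infty$ with the following
property. Suppose that $\dist(x,\bC)\leq\sigma_0$ on $N$, and that
$\omega\geq\frac12$ on the oriented tangent planes of $N$. If $N$ is
sufficiently close in measure to $\bC$ on $A_8$ and $e_2$ is sufficiently small,
then
\[
 \Big|\int_N\chi-\int_\bC\chi\Big|\leq C\big(e_1^{1+\alpha}+e_2\big).
\]
\end{proposition}

We use Simon's reduction in the following form, see \cite[\S2]{Simon83} and
\cite[Chapter 3]{Simon96}. Let $K$ be the kernel of the Jacobi operator of the
minimal submanifold $\Sigma$ of the sphere. There is a smooth family $\Sigma_a$
of distinct normal graphs over $\Sigma=\Sigma_0$ in the sphere, for $a\in K$
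with $|a|\leq a_0$, whose derivative at $a=0$ is the inclusion of $K$. The area
$f(a)$ of $\Sigma_a$ is real analytic, and the mean curvature $\vec H_a$ of
$\Sigma_a$ in the sphere satisfies
\begin{equation}\label{eq:reduction}
 \sup|\vec H_a|\leq C|\nabla f(a)|,\qquad
 |f(a)-f(0)|\leq C|\nabla f(a)|^{1+\alpha}.
\end{equation}
The second bound is {\L}ojasiewicz's inequality.

Let $\bC_a$ be the cone over $\Sigma_a$, and let $K_a$ be the space of normal
velocities of the family at $a$. On normal fields of $\Sigma_a$ in the sphere
define
\[
 \cL_aY=\Delta^\perp Y+\sum_{i,j}\langle A_{ij},Y\rangle A_{ij}+(n-1)Y ,
\]
where $A$ is the second fundamental form. Thus $\cL_0$ is the Jacobi operator.
We decrease $a_0$ so that
\begin{equation}\label{eq:almostkernel}
 \sup|\cL_aZ|\leq C|a|\sup|Z|\qquad\text{for }Z\in K_a,
\end{equation}
and so that every smooth normal field $g$ can be written as
\begin{equation}\label{eq:solve}
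 g=\cL_aY+Z,\qquad Z\in K_a,\qquad \|Y\|_{C^1}+\sup|Z|\leq C\sup|g| .
\end{equation}
The latter is possible because $(Y,Z)\mapsto\cL_0Y+Z$ maps $W^{2,p}\times K$
onto $L^p$ for $p>n$, and surjectivity is an open condition.

\begin{proof}[Proof of Proposition \ref{prop:cone}]
Choose $\sigma_0$ and $a_0$ so small that $N$ lies in a thin conical tubular
neighbourhood of each $\bC_a$, and that $\omega\geq\frac12$ on $\bC_a$. Let $a$
minimize $\int_N\chi\dist(x,\bC_a)^2$. For $N=\bC$ the only minimizer is $0$. So
closeness in measure makes $|a|$ as small as we please, and the minimum is
interior. Put
\[
 V=\bC_a,\qquad b=|\nabla f(a)| .
\]
Let $\pi$ be the nearest point projection to $V$, and put $v=x-\pi(x)$. Both
maps are homogeneous of degree one. At a point of $N$, let $S$ and $T$ be the
orthogonal projections to the tangent planes of $N$ at $x$ and of $V$ at
$\pi(x)$. Define
\[
 \xi^2=n-\tr(ST),\qquad Q=|v|^2+\xi^2+b^2,\qquad
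 E=\int_{N\cap A_5}Q,\qquad \eta=e_1+E .
\]

We have $D\pi=(1-A_v)^{-1}T$, where $A_v$ is the shape operator of $V$ in the
direction $v$. By \eqref{eq:reduction}, $\tr A_v=O(b|v|)$. Since
$\omega\geq\frac12$ on both oriented planes $\vec S$ and $\vec T$, the plane
$\vec S$ stays a definite distance from $-\vec T$. Hence
$\langle\vec S,\vec T\rangle=1+O(\xi^2)$, and the signed Jacobian of $\pi|_N$ is
\begin{equation}\label{eq:jac}
 \cJ=\det(1-A_v)^{-1}\langle\vec S,\vec T\rangle=1+O(Q).
\end{equation}

\smallskip
\emph{Step 1: the height controls $E$.}
We have
\[
 \dv_Nv=n-\tr(S\,D\pi)=\xi^2+O\big(b|v|+\xi|v|+|v|^2\big),\qquad |Sv|\leq\xi|v| .
\]
Apply the first variation formula to $\zeta^2v$, where $\zeta$ is a cutoff which
equals $1$ on $A_5$ and is supported in $A_6$. Young's inequality gives
\begin{equation}\label{eq:cacc}
 E\leq C\Big(\int_{N\cap A_6}|v|^2+b^2+e_2\Big).
\end{equation}
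In particular $E$ is as small as we please.

Next let $U=|v|^2/|x|^2$. This function is homogeneous of degree zero, and
$|DU|\leq C|v|$ on $A_8$. For a suitable constant $c>0$ there is a Lipschitz
function $h(r)$, vanishing outside $(\frac16,6)$, with
$nh+rh'=1_{(1/6,6)}-c\chi$. Then
\[
 \dv_N(hUx)=U(nh+rh')-U\frac{h'}{r}|x^\perp|^2-h\langle DU,x^\perp\rangle .
\]
The first variation formula and Young's inequality give
$\int_{N\cap A_6}U\leq C\int_N\chi U+Ce_2$. So \eqref{eq:cacc} improves to
\begin{equation}\label{eq:step1}
 E\leq C\Big(\int_{N\cap A_2}|v|^2+b^2+e_2\Big).
\end{equation}

\smallskip
\emph{Step 2: the degree is one.}
The part of $N$ over $V\cap A_4$ lies in $A_5$, and $\pi$ is proper on it. For
almost every $y\in V\cap A_4$, sum over the points of $N$ above $y$ to define
\[
 k(y)=\sum1,\qquad D(y)=\sum\sgn\cJ,\qquad \bar v(y)=\sum(\sgn\cJ)\,v .
\]
By the area formula, $D$ and $\bar v$ are the push-forwards of $\cJ$ and
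$\cJ v$. Stokes' theorem on $N$ shows that $D$ has total variation at most
$C\beta$ on the connected set $V\cap A_4$. Since $D$ is integer-valued, the
Poincar\'e inequality gives an integer $D_0$ with
$\int_{V\cap A_4}|D-D_0|\leq C\beta$.

Now $\chi(x)=\chi(\pi(x))+O(|v|^2)$, so by \eqref{eq:jac}
\[
 \int_N\chi=\int_V\chi D+O(E)=D_0\int_V\chi+O(E+\beta).
\]
Closeness in measure forces $D_0=1$. Therefore
\begin{equation}\label{eq:area}
 \Big|\int_N\chi-\int_V\chi\Big|\leq C(E+\beta).
\end{equation}
Moreover, $k-D$ is the push-forward of $|\cJ|-\cJ=O(Q)$. Hence
$\int_{V\cap A_4}|k-1|\leq C(E+\beta)$, and the integral of $k$ over
$\{k\geq2\}$ obeys the same bound. Above points with $k=1$ we have
$|v|=|\bar v\circ\pi|$. It follows that
\begin{equation}\label{eq:L1}
 \int_{N\cap A_2}|v|\leq\int_{V\cap A_3}|\bar v|+C(E+\beta).
\end{equation}

\smallskip
\emph{Step 3: $\bar v$ is almost homogeneous.}
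Write $r=|y|$ on $V$ and $r=|\pi(x)|$ near $V$. Let $\nabla$ be the normal
connection of $V$, as well as its pull-back by $\pi$. Let $Y$ be a smooth normal
field with compact support in $V\cap A_3$. We apply Stokes' theorem on $N$ to
the $(n-1)$-form
\[
 \langle v/r,Y\circ\pi\rangle\,\pi^*(\iota_y\vol_V).
\]
By homogeneity, the contraction of the $n$-form
$\nabla(v/r)\wedge\pi^*(\iota_y\vol_V)$ with the position vector $x$ vanishes.
As $\vec S$ contains $x-x^\perp$, the value of this form on $\vec S$ is
$O(|x^\perp|)$. We obtain
\[
 \Big|\int_V\langle\bar v/r,\ r\partial_rY+nY\rangle\Big|\leq Ce_1\sup|Y| .
\]
In polar coordinates this says that $\partial_r(\bar v/r)$ is a measure of mass
at most $Ce_1$ on $V\cap A_3$. Let $w$ be the normal field on $\Sigma_a$
obtained by averaging $\bar v/r$ over $r\in(\frac13,3)$. Then
\begin{equation}\label{eq:homog}
 \int_{V\cap A_3}|\bar v-rw|\leq Ce_1 .
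\end{equation}

Differentiating the minimality of $a$ gives
$\int_N\chi\langle v,rZ\circ\pi\rangle=0$ for all $Z\in K_a$, where $Z$ is
extended to be constant along rays. By \eqref{eq:jac} and \eqref{eq:homog},
\begin{equation}\label{eq:orth}
 \Big|\int_{\Sigma_a}\langle w,Z\rangle\Big|\leq C\eta\sup|Z|\qquad\text{for }Z\in K_a .
\end{equation}

\smallskip
\emph{Step 4: the linearized equation.}
Let $Y$ be as in Step 3. Let $\tau_i$ be an orthonormal basis of the tangent
plane of $V$, and consider the $n$-form
\[
 \Psi=\sum_i\langle\nabla v,\nabla_{\tau_i}Y\circ\pi\rangle\wedge\pi^*(\iota_{\tau_i}\vol_V).
\]
We claim that on $N$
\begin{equation}\label{eq:expand}
 \dv_N(Y\circ\pi)=\Psi(\vec S)-\big(\tr A_Y+\tr(A_YA_v)\big)\cJ+O(Q)\|Y\|_{C^1}.
\end{equation}
Where $\xi$ is bounded below there is nothing to prove. Where $\xi$ is small,
$\vec S$ is the positively oriented graph over $\vec T$ of a linear map $B$ with
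$|B|\leq C\xi$. The derivative of $Y\circ\pi$ in a direction $e$ is
$\nabla_{D\pi e}Y-A_Y(D\pi e)$, and $\nabla_ev$ is the part of $e$ normal to
$V$. So the contribution of $\nabla Y$ to the divergence, and also
$\Psi(\vec S)$, both equal
\[
 \sum_i\langle\nabla_{\tau_i}Y,B\tau_i\rangle+O(Q)|\nabla Y| .
\]
Since $TST=T+O(\xi^2)$, the contribution of $A_Y$ is
$-\tr A_Y-\tr(A_YA_v)+O(Q)|Y|$. Together with \eqref{eq:jac} this proves
\eqref{eq:expand}.

The exterior derivative of
$\sum_i\langle v,\nabla_{\tau_i}Y\circ\pi\rangle\,\pi^*(\iota_{\tau_i}\vol_V)$ is
\[
 \Psi+\langle v,\Delta^\perp Y\circ\pi\rangle\,\pi^*\vol_V .
\]
By Stokes' theorem,
$\int_N\Psi=-\int_V\langle\bar v,\Delta^\perp Y\rangle+O(\beta)\|Y\|_{C^1}$. By
the first variation formula, the left side of \eqref{eq:expand} has integral
$O(e_1)\sup|Y|$. Using $\int|D-1|\leq C\beta$, we arrive at
\[
 \Big|\int_V\tr A_Y+\langle\bar v,\Delta^\perp Y\rangle+\tr(A_YA_{\bar v})\Big|
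 \leq C\eta\|Y\|_{C^1}.
\]
Now take $Y=\zeta(r)Y_0$, where $Y_0$ is a normal field on $\Sigma_a$ and
$\zeta\in C_c^\infty(\frac13,3)$ is fixed with $\int\zeta r^{n-2}\,dr=1$. Note
that
\[
 \int r^n\Big(\zeta''+\frac{n-1}{r}\zeta'\Big)\,dr=n-1 .
\]
Replacing $\bar v$ by $rw$ with the help of \eqref{eq:homog}, we get
\begin{equation}\label{eq:linear}
 \Big|\int_{\Sigma_a}\langle\vec H_a,Y_0\rangle+\langle w,\cL_aY_0\rangle\Big|
 \leq C\eta\big(\|Y_0\|_{C^1}+\sup|\cL_aY_0|\big).
\end{equation}

If $Y_0\in K_a$ is the velocity in a unit direction $\dot a$, then
$\int\langle\vec H_a,Y_0\rangle=-\partial_{\dot a}f(a)$. So \eqref{eq:linear}
and \eqref{eq:almostkernel} give
\[
 b\leq C\eta+C|a|\,\|w\|_{L^1}.
\]
On the other hand, decompose any smooth $g$ with $|g|\leq1$ as in
\eqref{eq:solve}. Then \eqref{eq:linear}, \eqref{eq:orth} and
\eqref{eq:reduction} give $\int\langle w,g\rangle\leq C(\eta+b)$. Hence
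$\|w\|_{L^1}\leq C(\eta+b)$. As $|a|$ is small, we conclude that
$b+\|w\|_{L^1}\leq C\eta$. With \eqref{eq:L1} and \eqref{eq:homog} this yields
\begin{equation}\label{eq:step4}
 b+\int_{N\cap A_2}|v|\leq C\eta .
\end{equation}

\smallskip
\emph{Step 5: conclusion.}
Apply \eqref{eq:MS} to $\zeta|v|^2$, where $\zeta$ is a cutoff which equals $1$
on $A_2$ and is supported in $A_3$. Since $|\nabla|v|^2|\leq2\xi|v|$ on $N$, we
get
\[
 \|v\|_{L^{2q}(N\cap A_2)}^2\leq C(E+e_2).
\]
Interpolating with \eqref{eq:step4}, we find for every $s>0$ that
\[
 \int_{N\cap A_2}|v|^2\leq s(E+e_2)+C_s\eta^2 .
\]
Insert this and \eqref{eq:step4} into \eqref{eq:step1}, and choose $s$ small.
Because $e_1^2\leq Ce_2$, the result is $E\leq C(E^2+e_2)$. As $E$ is small, it
follows that $E\leq Ce_2$, and then $b\leq C(e_1+e_2)$ by \eqref{eq:step4}.
Finally, $\int_V\chi$ is a fixed multiple of $f(a)$. So \eqref{eq:area} and
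\eqref{eq:reduction} give
\[
 \Big|\int_N\chi-\int_\bC\chi\Big|\leq Ce_2+Cb^{1+\alpha}\leq C\big(e_1^{1+\alpha}+e_2\big).
 \qedhere
\]
\end{proof}

\section{Convergence}\label{sec:convergence}

Fix a graded cone $\cC$ with regular phases. Its phases may intersect in $\C^n$,
but they become disjoint away from the vertex once the angle is added as a
coordinate. This allows us to cut a nearby slice into pieces to which
Proposition \ref{prop:cone} applies.

\begin{lemma}\label{lem:loj}
There are $\delta_0>0$ and $C<\infty$ such that every slice $L$ with
$\bd(\hat\mu_L,\hat\mu_\cC)<\delta_0$ and $\|\Phi\|+\varrho\leq\eps\leq\delta_0$
satisfies
\[
 |\cF(L)-\cF(\cC)|\leq C\frac{\eps}{|\log\eps|^2}.
\]
\end{lemma}

\begin{proof}
Split each phase into the cones over the components of its link, and relabel
these cones $\bC_j$, with angles $\theta_j$. The sets
$\hat\bC_j=\bC_j\times\{\theta_j\}$ are smooth and pairwise disjoint over
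$\R^m\setminus\{0\}$. Choose $\sigma\in(0,\frac14)$ so that their
$3\sigma$-neighbourhoods are disjoint tubular neighbourhoods over $A_9$, and so
that $2\sigma$ is less than the constant $\sigma_0$ of Proposition
\ref{prop:cone} for each $\bC_j$.

Let $w$ be the function $\dist((x,\theta),\bigcup_j\hat\bC_j)$ on $L$. By
\eqref{eq:pointwise},
\[
 |\nabla w|+|\vec H|\leq C(1+|\Phi|)\qquad\text{on }L\cap B_9 .
\]
If $\delta_0$ is small, then $\{w>\sigma/2\}\cap B_9$ has small area. Lemma
\ref{lem:small}, applied to $2w/\sigma-1$ with $R=8$ and $M=C\eps^2$, gives
\begin{equation}\label{eq:rest}
 \mu(\{w\geq\sigma\}\cap B_8)\leq C\eps^2,\qquad\text{hence}\qquad
 \int_{\{w\geq\sigma\}\cap B_8}|\nabla w|\leq C\eps^2 .
\end{equation}
By the coarea formula and Sard's theorem, $w|_{L\cap A_8}$ has a regular value
$c\in(\sigma,2\sigma)$ with
\[
 \ch^{n-1}(\{w=c\}\cap A_8)\leq C\eps^2 .
\]

Let $N_j$ be the part of $L\cap A_8$ on which
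$\dist((x,\theta),\hat\bC_j)\leq c$. It is a properly immersed manifold with
boundary in $A_8$, and it is close in measure to $\bC_j$ when $\delta_0$ is
small. Let $\omega_j$ be the constant form $\mathrm{Re}(e^{-i\theta_j}\Omega)$
on $T_0X$, extended to $\R^m$ by orthogonal projection. It calibrates $\bC_j$,
and on $N_j$ it has the value $\cos(\theta-\theta_j)+O(\varrho)\geq\frac12$. By
Proposition \ref{prop:inner}, $N_j$ satisfies
\[
 e_1\leq C\eps,\qquad e_2\leq C\eps^{1+\kappa}.
\]
We apply Proposition \ref{prop:cone} to each $N_j$, and bound the rest of
$L\cap A_8$ by \eqref{eq:rest}. For some $\alpha>0$ this gives
\[
 \Big|\int_L\chi-\cF(\cC)\Big|\leq C\eps^{1+\alpha}.
\]
The lemma now follows from Proposition \ref{prop:local}.
\end{proof}

Consider a graded flow satisfying \eqref{eq:bounds}. The rescaled Lagrangians
$\tilde L_\tau\subset e^{\tau/2}X$ are slices, where we take $\tau\geq0$ if $X$
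is compact. In that case $\varrho=e^{-\tau/2}$. After a tangential
reparametrization, \eqref{eq:flow} becomes
\[
 \partial_\tau x=\Phi-\vec P,\qquad
 \partial_\tau\theta=\rho^{-1}\dv(\rho\nabla\theta).
\]
For $\varphi\in C^2_c(\R^m\times\R)$, evaluated at $(x,\theta)$, we therefore have
\begin{equation}\label{eq:evol}
 \frac{d}{d\tau}\int\varphi\rho
 =\int\langle D_x\varphi-\varphi\Phi,\Phi-\vec P\rangle\rho
 -\int\langle\nabla\varphi_\theta,\nabla\theta\rangle\rho .
\end{equation}
By \eqref{eq:bounds} we may let a cutoff $\varphi$ tend to $1$, as in
\cite[Chapter 4]{Ecker04}. This gives Huisken's formula
$\frac{d}{d\tau}\cF(\tilde L_\tau)=-\int\langle\Phi,\Phi-\vec P\rangle\rho$ in
integrated form. Put
\[
 \eps(\tau)=\|\Phi\|+\varrho,\qquad
 W(\tau)=\cF(\tilde L_\tau)-\cF(\cC)+C_1\varrho^2 .
\]
Since $(\varrho^2)'=-\varrho^2$, for a large constant $C_1$ we have
\begin{equation}\label{eq:mono}
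 W'\leq-\tfrac14\eps^2\qquad\text{for almost every }\tau .
\end{equation}

\begin{lemma}\label{lem:length}
There are $w_0>0$ and $C<\infty$ with the following property. Suppose that
$\bd(\hat\mu_\tau,\hat\mu_\cC)<\delta_0$ and $|W(\tau)|\leq w_0$ for
$\tau\in[\tau_1,\tau_2)$, and that $W$ does not change sign there. Then
\begin{equation}\label{eq:W}
 |W|\,\big|\log|W|\big|^2\leq C\eps
\end{equation}
almost everywhere on this interval, and
\begin{equation}\label{eq:length}
 \bd(\hat\mu_{\tau_1},\hat\mu_{\tau_2})\leq\frac{C}{|\log w|},\qquad
 w=\max\{|W(\tau_1)|,|W(\tau_2)|\}.
\end{equation}
\end{lemma}

\begin{proof}
Take $w_0\leq\min\{\delta_0^2,e^{-1}\}$. If $\eps\geq|W|^{1/2}$, then
\eqref{eq:W} is clear. Otherwise $\eps<\delta_0$ and
$|\log\eps|\geq\frac12|\log|W||$, so \eqref{eq:W} follows from Lemma
\ref{lem:loj} and $\varrho\leq\eps$. If $\eps(\tau)=0$, we apply that lemma with
arbitrarily small positive $\eps$ to get $W(\tau)=0$.

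Where $W\neq0$, \eqref{eq:mono} and \eqref{eq:W} give
\[
 \Big|\frac{d}{d\tau}\frac{1}{|\log|W||}\Big|
 =\frac{|W'|}{|W|\,|\log|W||^2}\geq c\,\eps .
\]
Where $W=0$, we have $\eps=0$ almost everywhere by \eqref{eq:mono}. Since $|W|$
is monotone, we conclude that
\[
 \int_{\tau_1}^{\tau_2}(\eps+\eps^2)\,d\tau\leq\frac{C}{|\log w|}.
\]

It remains to bound the right side of \eqref{eq:evol} by $C(\eps+\eps^2)$ when
$\|\varphi\|_{C^2}\leq1$. This is clear for the first term. For the second,
\eqref{eq:weak} with $u=\varphi_\theta$ and \eqref{eq:pointwise} give
\[
 \Big|\int\langle\nabla\varphi_\theta,\nabla\theta\rangle\rho\Big|
 \leq C\eps+C\int(1+|\nabla\theta|)\,|\Phi|\,\rho\leq C(\eps+\eps^2).
\]
Integrating in $\tau$, and removing the restriction to compact supports by a
cutoff, we obtain
\begin{equation}\label{eq:speed}
 \bd(\hat\mu_{\tau_1},\hat\mu_{\tau_2})\leq C\int_{\tau_1}^{\tau_2}(\eps+\eps^2)\,d\tau .
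\end{equation}
This proves \eqref{eq:length}.
\end{proof}

Note that \eqref{eq:speed} holds on every time interval. In particular
$\hat\mu_\tau$ is continuous in $\tau$.

\begin{proof}[Proof of Theorem \ref{thm:mainthmref}]
\makeatletter\protected@edef\@currentlabel{1.1}\makeatother\label{thm:mainthmref}
We may assume that $\gamma<\delta_0$. By \eqref{eq:mono} the function $W$ is
non-increasing, and by ii) its limit is non-negative. Taking $\varphi=1$ in i),
we see that for small $\delta$
\[
 0\leq W(\tau)\leq W(\tau_0)\leq2\delta\leq w_0\qquad\text{for all }\tau\geq\tau_0 .
\]
Suppose that $\tau_2>\tau_0$ is the first time at which
$\bd(\hat\mu_{\tau_2},\hat\mu_\cC)=\gamma$. Lemma \ref{lem:length} on
$[\tau_0,\tau_2)$ gives
\[
 \gamma\leq\delta+\frac{C}{|\log(2\delta)|},
\]
which is false for small $\delta$. So $\bd(\hat\mu_\tau,\hat\mu_\cC)<\gamma$ for
all $\tau\geq\tau_0$, and Lemma \ref{lem:length} applies on every later
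interval.

By \eqref{eq:mono} and \eqref{eq:W} we have $W'\leq-cW^2$, and hence
\[
 W(\tau)\leq\min\Big\{e^{-1},\frac{C}{\tau-\tau_0}\Big\}.
\]
Then \eqref{eq:length} gives
\[
 \bd(\hat\mu_\tau,\hat\mu_{\tau'})\leq\frac{C}{\log(2+\tau-\tau_0)}
 \qquad\text{for }\tau'\geq\tau\geq\tau_0 .
\]
The measures $\hat\mu_\tau$ are precompact by \eqref{eq:bounds}. Thus they
converge to a measure $\hat\mu'$ at the stated rate.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:unique}]
For a), let $\tau_i\to\infty$ with $\hat\mu_{\tau_i}\to\hat\mu_\cC$. Then
$\Theta_{(0,0)}=\cF(\cC)$, so Theorem \ref{thm:main} applies with
$\tau_0=\tau_i$ for large $i$. The limit $\hat\mu'$ must be $\hat\mu_\cC$.
Finally, for $t<0$ the surface $\lambda L_{t/\lambda^2}$ equals
$\sqrt{-t}\,\tilde L_\tau$ with $\tau=\log(\lambda^2/|t|)$. Hence every sequence
of parabolic rescalings converges to the static cone $\cC$ at all negative
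times.

For b), let $\tau_i\to-\infty$ with $\hat\mu_{\tau_i}\to\hat\mu_\cC$. Here
$\varrho=0$, and $W\leq0$ tends to $0$ as $\tau\to-\infty$. Choose $\tau_*$ such
that $|W(\tau_*)|\leq w_0$ and $C/|\log|W(\tau_*)||<\delta_0/2$, with $C$ as in
\eqref{eq:length}. For large $i$, the first exit argument above shows that
$\bd(\hat\mu_\tau,\hat\mu_\cC)<\delta_0$ on $[\tau_i,\tau_*]$. We apply
\eqref{eq:length} on $[\tau_i,\tau]$ and let $i\to\infty$. This gives
\[
 \bd(\hat\mu_\tau,\hat\mu_\cC)\leq\frac{C}{|\log|W(\tau)||}
 \qquad\text{for }\tau\leq\tau_*,
\]
and the right side tends to $0$ as $\tau\to-\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:three}]
Each phase is a calibrated, hence area-minimizing, three-dimensional integral
cone. Its density at a point $y\neq0$ is at most that at the vertex, so it is
less than two. A tangent cone at $y$ is the product of a line with a
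two-dimensional area-minimizing cone. The latter is a sum of planes, see
\cite{Morgan82}, so the density at $y$ is an integer and therefore equals one.
By Allard's theorem \cite{Allard72}, the phase is smooth with multiplicity one
away from the vertex. Thus the tangent flow has regular phases, and Corollary
\ref{cor:unique} applies.
\end{proof}

\end{document}
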